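\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{{\mathbb R}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\ul}{{\rm ul}}
\newcommand{\jx}{\langle x\rangle}
\def\im{{\rm i}}
\numberwithin{equation}{section}

\begin{document}

\title{On convergence to standing waves at arbitrary energy in the 1D Cubic Schr\"odinger Equation with a double well potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
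\maketitle

\begin{abstract}
We exhibit a class of smooth double well potentials with two bound states for which every finite energy solution of the 1D defocusing cubic NLS converges, uniformly in space, to the set of standing waves. The data are of arbitrary size and have no symmetry, and the Fermi Golden Rule is proved rather than assumed. Two virial inequalities reduce the problem to a fully nonlinear two mode system. Absence of radiation places the solutions of this system in a Hardy space, and this forces one of the two modes to vanish.
\end{abstract}

\section{Introduction}

We study the defocusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\im\partial_t u=Hu+|u|^2u,\qquad H=-\partial_x^2+V,\qquad (t,x)\in\R^{1+1},
\end{equation}
where $V$ is smooth, real and vanishes at infinity. The mass and the energy
\[
M(u)=\int|u|^2dx,\qquad E(u)=\frac12\int\Big(|u_x|^2+V|u|^2+\frac12|u|^4\Big)dx
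\]
are conserved. Hence each $u_0\in H^1$ generates a unique global solution, bounded in $H^1$, see \cite{Caz}. A standing wave is a solution $e^{-\im\omega t}Q(x)$ with $\omega\in\R$ and $Q\in H^1$. We denote by $\mathcal S$ the set of all such profiles $Q$, including $0$.

When $H$ has at least two eigenvalues, the linear equation has localized solutions that beat forever between the eigenmodes. Cuccagna and Maeda \cite{CM} proved that \emph{small} solutions of \eqref{nls} lose these beats and approach a standing wave locally in space. They assume a nonresonance condition, a Fermi Golden Rule (FGR) and a repulsivity condition. The soliton resolution conjecture predicts that the smallness of the data is irrelevant. The aim of this paper is to confirm the convergence to standing waves for all data in $H^1$, for a class of potentials with two bound states.

\subsection{Set up}

The potential is a shallow perturbation of a fixed crater $V_0$, divided into two wells by a thin barrier.

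\begin{assumption}\label{ass:V0}
$V_0\in C^\infty(\R,\R)$ is even, and there are $\ell\ge10$, $R_0\ge2$ and $x_0>0$ such that:
\begin{enumerate}
\item $V_0(x)=\ell(\ell+1)x^{-2}$ for $|x|\ge R_0$;
\item $V_0\le0$ on $[0,x_0]$ and $V_0\ge0$ on $[x_0,\infty)$;
\item $-\phi''+V_0\phi=0$ for an odd function $\phi$ with $\|\phi\|_{L^2}=1$ and $\phi>0$ on $(0,\infty)$.
\end{enumerate}
\end{assumption}

\begin{remark}
The third condition only fixes the depth of the crater. Let $V_*\ge0$ be smooth and even, satisfy the first condition and vanish on $[-1,1]$. Let $U\ge0$ be a nonzero even bump supported in $[-1,1]$. The solution of $f''=(V_*-cU)f$ which equals $x^{-\ell}$ near $+\infty$ is positive on $[0,\infty)$ for $c=0$, and has a zero there for $c$ large. For the least $c$ at which it has a zero, that zero is $x=0$. For this $c$, $V_0=V_*-cU$ satisfies Assumption \ref{ass:V0}.
\end{remark}

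Fix an even $b\in C_c^\infty(-1,1)$ with $\int b=1$ and $xb'(x)\le0$. We consider
\begin{equation}\label{eq:V}
V=V_0+W+B_q,\qquad B_q(x)=q^3b(q^2x),\qquad \delta:=q^{-1}+\|W\|_{C^1},
\end{equation}
where $q>0$ and $W$ is any smooth, real, even function supported in $[-R_0,R_0]$. We also fix $0<\rho<1/3$.

\begin{assumption}\label{ass:spec}
$H$ has a negative eigenvalue with an odd eigenfunction. Its lowest even and odd eigenvalues $\omega_1<\omega_2<0$ satisfy $|\omega_2|\le\rho|\omega_1|$.
\end{assumption}

\begin{remark}\label{rem:example}
Let $W=q^{-2}W_0$ with $\int W_0\phi^2<0$, and let $q$ be large. The test function $\phi$ gives $\omega_2<0$, because $\int B_q\phi^2=O(q^{-3})$. Also $\omega_2\ge-\|W\|_{L^\infty}$, because $-\partial_x^2+V_0\ge0$ on odd functions. Let $\chi$ be an even cutoff equal to $1$ near $0$. The test function $|\phi|+2\phi'(0)q^{-1}\chi$ gives $\omega_1\le-4\phi'(0)^2q^{-1}+O(q^{-2})$. So Assumption \ref{ass:spec} holds, and it persists under small changes of $W$.
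\end{remark}

We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $V_0$, the profile $b$ and $\rho$, unless further dependence is indicated. In particular, $C$ is independent of $q$, of $W$ and of the solution. We set $\jx=\sqrt{1+x^2}$ and $(f,g)=\int f\overline g\,dx$. We denote by $\phi_1,\phi_2$ real normalized eigenfunctions for $\omega_1,\omega_2$, and by $\mathcal S_1$ and $\mathcal S_2$ the sets of even and of odd elements of $\mathcal S$.

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
Let $V_0$ satisfy Assumption \ref{ass:V0}. There is $\delta_0>0$ such that the following holds for every potential \eqref{eq:V} with $\delta\le\delta_0$ which satisfies Assumption \ref{ass:spec}.
\begin{enumerate}
\item The only eigenvalues of $H$ are $\omega_1$ and $\omega_2$. We have $\mathcal S=\mathcal S_1\cup\mathcal S_2$, and each $\mathcal S_j$ contains at most one profile of any given mass, up to a phase.
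\item For every $u_0\in H^1(\R)$, the solution of \eqref{nls} satisfies
\begin{equation}\label{eq:main}
\lim_{t\to\pm\infty}\ \inf_{Q\in\mathcal S}\|u(t)-Q\|_{L^\infty(\R)}=0 .
\end{equation}
\item In each time direction, the set of limit points of $u(t)$ in $L^\infty$ is compact and connected. If $E(u_0)<0$, it lies in just one of the families $\mathcal S_1$, $\mathcal S_2$.
\end{enumerate}
\end{theorem}

The constant $\delta_0$ is independent of $u_0$. The families $\mathcal S_1$ and $\mathcal S_2$ contain the ground states and the excited states which bifurcate from $\omega_1$ and $\omega_2$.

\begin{remark}\label{rem:limits}
The theorem falls short of full soliton resolution in several respects. The potentials are special: they are even, their two levels are weakly bound, and they have a repulsive $x^{-2}$ tail. In particular they are not among the exponentially decaying potentials of \cite{CM}. Unlike \cite{CM}, we do not prove that the amplitude of the limiting wave converges, so we do not exclude a slow drift inside $\mathcal S$. We describe the radiation only by showing that it tends to zero in $L^\infty$.
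\end{remark}

\begin{remark}
The number $1/3$ has a meaning in the two mode system \eqref{eq:dimer} below. It is the ratio of eigenvalues beyond which the excited states undergo a symmetry breaking bifurcation before their frequency reaches the continuous spectrum. The condition $\ell\ge10$ is only a convenience.
\end{remark}

Selection of standing waves at small energy goes back to Tsai and Yau \cite{TY} and to Soffer and Weinstein \cite{SW}. A general result in 3D is in \cite{CM15}. In 1D the cubic term is long range; besides \cite{CM}, see Chen \cite{Chen} and Cuccagna and Maeda \cite{CM24} for the case of one eigenvalue.

For large data, Tao \cite{Tao07,Tao08} constructed compact attractors in high dimensions. In 1D, Soffer and Stewart \cite{SS} split the solutions of defocusing equations with a power $p>5$ and a potential into a free wave and a weakly localized part. These works do not identify the localized part. It has been identified for the radial energy critical wave equation with a potential by Jia, Liu and Xu \cite{JLX}, and for Klein--Gordon fields coupled to a nonlinear oscillator by Komech and Komech \cite{KK}, see also \cite{KoKo}. The first argument uses finite speed of propagation and the second uses a bounded spectral gap. Neither is available for \eqref{nls}. We know of no earlier published result like \eqref{eq:main} for the cubic NLS in the presence of an excited state.

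The proof follows the compactness and rigidity scheme of Martel and Merle \cite{MM}. Exterior virial and interaction Morawetz estimates with moving cutoffs are in \cite{SS}, building on \cite{CGT,PV}. We use them on curves which go to infinity in both time directions from a given late time. The change of unknown in Lemma \ref{lem:ext} is that of Kowalczyk, Martel and Mu\~noz \cite{KMM}. A second virial inequality, with a weight built from $\phi$, shows that a solution of any size leaves behind a mass $O(\delta)$.

This does not reduce the problem to a theorem for small data. The remaining mass can shift the frequencies by as much as $|\omega_1|$, so the two modes interact nonlinearly at leading order. Their dynamics is given by the two mode system familiar from \cite{KKSW,MW}. As in \cite{KK}, absence of radiation confines the time spectrum of the nonlinear term. Here it is confined only to a half line, where the Titchmarsh theorem used in \cite{KK} does not apply. We replace that theorem by an algebraic argument in the Hardy space $H^\infty$.

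\section{The compactness argument}

\begin{definition}
A function $w\in L^\infty(\R,H^1)$ is \emph{trapped} if $\{w(t)\ |\ t\in\R\}$ is relatively compact in $L^2$.
\end{definition}

We use the norms
\begin{align*}
\|w\|_{\X_m}^2&=\sup_{T\in\R}\Big(\|\jx^mw(T)\|_{L^2}^2+\int_T^{T+1}\|\jx^mw_x\|_{L^2}^2dt\Big),\\
\|F\|_{\Y_m}^2&=\sup_{T\in\R}\int_T^{T+1}\|\jx^mF\|_{L^2}^2dt,\qquad
\|w\|_\loc=\sup_{t\in\R}\|w(t)\|_{L^2(|x|\le R_0)} .
\end{align*}
For functions of $t$ alone we set $\|f\|_\ul=\sup_T\|f\|_{L^2(T,T+1)}$. We abbreviate
\[
\X=\X_{\ell-5},\qquad \X^+=\X_{\ell-2},\qquad \Y=\Y_{\ell-2},\qquad \Y^+=\Y_{\ell+4}.
\]
Since $\|f\|_{L^6}^6\lesssim\|f\|_{L^2}^4\|f'\|_{L^2}^2$ and $3(\ell-5)\ge\ell+4$, we have
\begin{equation}\label{eq:tri}
\|w_1w_2w_3\|_{\Y}\le\|w_1w_2w_3\|_{\Y^+}\lesssim\|w_1\|_\X\|w_2\|_\X\|w_3\|_\X .
\end{equation}

From now on the assumptions of Theorem \ref{thm:main} are in force, with $\delta_0$ small. The proof rests on five propositions.

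\begin{proposition}[Limit solutions]\label{prop:limit}
Let $u$ be an $H^1$ solution of \eqref{nls} and let $T_n\to\infty$. Then there is a trapped solution $U$ of \eqref{nls} such that $u(T_n)\to U(0)$ in $L^\infty(\R)$ along a subsequence.
\end{proposition}

The next estimate concerns the equation
\begin{equation}\label{eq:w}
\im\partial_tw=Hw+\kappa|w|^2w+F,\qquad \kappa\in\{0,1\},\quad F\in\Y .
\end{equation}

\begin{proposition}[Localization]\label{prop:loc}
Let $w$ be a trapped solution of \eqref{eq:w}. For all $T\in\R$ and $L\ge1$,
\begin{multline}\label{eq:shell}
\int_{L\le|x|\le2L}|w(T)|^2dx+\int_T^{T+L^2}\!\!\int_{L\le|x|\le2L}\big(|w_x|^2+\kappa|w|^4\big)dx\,dt\\
\lesssim L^{2-2\ell}\|w\|_\loc^2+L^{8-2\ell}\|F\|_\Y^2 .
\end{multline}
Furthermore,
\begin{equation}\label{eq:X}
\|w\|_\X+q^{1/2}\|w(\cdot,0)\|_\ul\lesssim\|w\|_\loc+\|F\|_\Y .
\end{equation}
If $F=0$, we can replace $\X$ by $\X^+$.
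\end{proposition}

\begin{proposition}[Bound on the trapped mass]\label{prop:mass}
Every trapped solution of \eqref{nls} satisfies $M(u)\lesssim\delta$.
\end{proposition}

Set $P=1-(\cdot,\phi_1)\phi_1-(\cdot,\phi_2)\phi_2$.

\begin{proposition}[Continuous modes]\label{prop:cont}
We have $\|\phi_j\|_{\X^+}\lesssim1$. As $\delta\to0$, we have $\omega_j\to0$ and $|\phi_j|\to|\phi|$ in $L^2\cap L^4$. Every trapped solution of \eqref{eq:w} with $\kappa=0$ satisfies
\begin{equation}\label{eq:P}
\|Pw\|_\X\lesssim\|F\|_\Y .
\end{equation}
\end{proposition}

\begin{proposition}[Rigidity]\label{prop:rigid}
Every trapped solution of \eqref{nls} is an even or an odd standing wave. Two of them with the same parity and the same mass differ by a constant phase.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
An eigenfunction $f=Pf$ with eigenvalue $\omega$ gives the trapped solution $e^{-\im\omega t}f$, so $f=0$ by \eqref{eq:P}. Standing waves are trapped, so the rest of the first claim follows from Proposition \ref{prop:rigid}.

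Propositions \ref{prop:limit} and \ref{prop:rigid} give \eqref{eq:main} for $t\to+\infty$. They also show that the curve $\{u(t)\ |\ t\ge0\}$ is relatively compact in $L^\infty$. Hence its limit set is compact and connected. A limit point $Q$ is also a weak limit in $H^1$, so $E(Q)\le E(u_0)$. If $E(u_0)<0$, then $0$ is not a limit point, and the closed sets $\mathcal S_1$ and $\mathcal S_2$ meet only at $0$. For $t\to-\infty$, consider $\overline{u(-t)}$.
\end{proof}

In Sect.\ \ref{sec:vir1} we prove Propositions \ref{prop:limit} and \ref{prop:loc}. In Sects.\ \ref{sec:vir2} and \ref{sec:cont} we prove Propositions \ref{prop:mass} and \ref{prop:cont}. Sect.\ \ref{sec:modes} contains two lemmas on the discrete modes, and Sect.\ \ref{sec:FGR} completes the proof of Proposition \ref{prop:rigid}.

\section{Proof of Propositions \ref{prop:limit} and \ref{prop:loc}: the first virial inequality}\label{sec:vir1}

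For a solution of \eqref{eq:w} set $n=|w|^2$ and $p=\Im(\overline ww_x)$. If $\psi(t,x)$ is real and bounded, with bounded derivatives $\psi_t,\psi_x,\psi_{xx},\psi_{xxx}$, then
\begin{multline}\label{eq:virial}
\frac d{dt}\int\psi p=\int\Big(\psi_tp+2\psi_x|w_x|^2-\frac12\psi_{xxx}n-\psi V'n+\frac\kappa2\psi_xn^2\Big)\\
+\Re\int\overline F\,(2\psi w_x+\psi_xw).
\end{multline}
For $w\in L^\infty(\R,H^1)$ this is justified by mollifying the equation in time.

Let $\Psi$ be the bounded odd function with $\Psi'(y)=|y|^{2\ell}(1+|y|)^{-2\ell-5}$. Given a locally Lipschitz function $\gamma(t)\ge1$, set $y=x/\gamma(t)$, $\psi=\Psi(y)$ and
\[
\mathcal I_\gamma=\int\psi p,\qquad
\mathcal D_\gamma=\int\psi_x\Big(|w_x|^2+\frac{(1+|y|)^4}{x^2}n+\kappa n^2\Big).
\]

\begin{lemma}\label{lem:ext}
There are $c,\epsilon_0>0$ such that, if $|\dot\gamma|\le\epsilon_0/\gamma$, then
\begin{equation}\label{eq:ext}
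\frac d{dt}\mathcal I_\gamma\ge c\,\mathcal D_\gamma-C\gamma^{-2\ell-1}\|w\|_\loc^2-C\gamma^{5-2\ell}\|\jx^{\ell-2}F(t)\|_{L^2}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Set $f=\sqrt{\psi_x}\,w$. Integrating by parts and using $(\log\psi_x)_{xx}\ge-2\ell x^{-2}$, we get
\[
\int\Big(2\psi_x|w_x|^2-\frac12\psi_{xxx}n\Big)=\int\Big(2|f_x|^2+\frac12(\log\psi_x)_{xx}|f|^2\Big)\ge\int\Big(2|f_x|^2-\ell\frac{|f|^2}{x^2}\Big).
\]
Let $\Theta=\Psi(y)/(y\Psi'(y))$. Since $(1+|y|)^{-2\ell-5}$ decreases with $|y|$, we have $\Theta\ge1/(2\ell+1)$. Moreover $\Theta$ is comparable to $(1+|y|)^4$. For $|x|\ge R_0$,
\[
-\psi V'n-\ell\frac{|f|^2}{x^2}=\big(2\ell(\ell+1)\Theta-\ell\big)\frac{|f|^2}{x^2}\ge\ell\,\Theta\frac{|f|^2}{x^2}.
\]
For $|x|\le R_0$ we have $-\psi B_q'\ge0$, while $|\psi(V_0'+W')|+\Theta\psi_xx^{-2}\lesssim\gamma^{-2\ell-1}$. Finally $\psi_x|w_x|^2\lesssim|f_x|^2+x^{-2}|f|^2$. Therefore the terms of \eqref{eq:virial} without $\psi_t$ and $F$ add up to at least $3c\mathcal D_\gamma-C\gamma^{-2\ell-1}\|w\|_\loc^2$, for some $c>0$.

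Next, $|\psi_t|=|\dot\gamma y|\psi_x\le\epsilon_0y^2|x|^{-1}\psi_x$. So $\int|\psi_tp|\le c\mathcal D_\gamma$ for $\epsilon_0$ small.

Since $\psi_x\lesssim|\psi/x|$, the term with $F$ is bounded by $c\mathcal D_\gamma+C\int\psi^2\psi_x^{-1}|F|^2$. We have $\Psi^2/\Psi'\lesssim|y|^{2\ell+2}$ for $|y|\le1$ and $\Psi^2/\Psi'\lesssim|y|^5$ for $|y|\ge1$. Hence $\psi^2/\psi_x\lesssim\gamma|y|^{2\ell-4}$, which gives \eqref{eq:ext}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loc}]
Let $K^2$ be the right hand side of \eqref{eq:shell}. Choose $\gamma=(L^2+\epsilon_0|t-T|)^{1/2}$. Since $w$ is trapped, $|\mathcal I_\gamma|\le\|\psi w\|_{L^2}\|w_x\|_{L^2}\to0$ as $t\to\pm\infty$. Integrating \eqref{eq:ext} over $\R$ gives $\int\mathcal D_\gamma dt\lesssim L^{-1}K^2$. On the box $|t-T|\le L^2$, $L/2\le|x|\le4L$, the function $\psi_x$ is comparable to $1/L$. Thus
\begin{equation}\label{eq:box}
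\int_{|t-T|\le L^2}\int_{L/2\le|x|\le4L}\big(|w_x|^2+L^{-2}n+\kappa n^2\big)\lesssim K^2 .
\end{equation}
Let $m_L(t)=\int\zeta(|x|/L)n$, where $0\le\zeta\in C_c^\infty(1/2,4)$ equals $1$ on $[1,2]$. By \eqref{eq:box}, the mean of $m_L$ over $|t-T|\le L^2$ is $O(K^2)$. We have
\[
|\dot m_L|\lesssim\int_{L/2\le|x|\le4L}\big(L^{-1}|w||w_x|+|w||F|\big).
\]
So the variation of $m_L$ over the same interval is $O(K^2+KL^{4-\ell}\|F\|_\Y)=O(K^2)$. This proves \eqref{eq:shell}.

Summing \eqref{eq:shell} over dyadic $L$ gives the part of the $\X$ norm coming from $|x|\ge1$, and that of the $\X^+$ norm if $F=0$. It remains to treat $|x|\le1$.

The function $-xB_q'$ is nonnegative, has integral $q$ and is supported in $|x|\le q^{-2}$. Also $|f(0)|^2\le2|f(x)|^2+2|x|\|f'\|_{L^2(-1,1)}^2$ for $|x|\le1$. Therefore
\begin{equation}\label{eq:barrier}
-\int xB_q'|f|^2\ge\frac q2|f(0)|^2-\frac1q\|f'\|_{L^2(-1,1)}^2\qquad\text{for }f\in H^1 .
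\end{equation}
Fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Let $\varrho(t)=\chi(t-T)$. Integrate \eqref{eq:virial} over $\R$ with $\psi=\varrho^2x\chi(x)^2$. By Young's inequality,
\begin{multline*}
\int\varrho^2\Big(\int_{-1}^1|w_x|^2-\int xB_q'n\Big)dt\\
\lesssim\int_{T-2}^{T+2}\Big(\int_{1\le|x|\le2}\big(|w_x|^2+\kappa n^2\big)+\int_{|x|\le2}\big(n+|F|^2\big)\Big)dt .
\end{multline*}
Now \eqref{eq:barrier} and \eqref{eq:shell} with $L=1$ yield \eqref{eq:X}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
Here $w=u$, $\kappa=1$, $F=0$, and the constants may depend on $u$. Let $\mathsf m=\int_{-\infty}^xn$, so that $\mathsf m_t=-2p$. Let $\psi^+=\psi1_{x>0}$. From
\[
p_t=-\Big(2|u_x|^2-\frac12n_{xx}+\frac12n^2\Big)_x-V'n,\qquad n|u_x|^2-p^2=\frac14n_x^2,
\]
we obtain
\begin{multline*}
\frac d{dt}\int\psi^+\mathsf m\,p=\int\Big[\psi^+\Big(n_x^2+\frac12n^3\Big)+\psi_x^+\mathsf m\Big(2|u_x|^2+\frac12n^2\Big)-\psi^+\mathsf mV'n\Big]\\
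+\int\Big[\psi_t^+\mathsf m\,p+\frac12\psi_{xx}^+(\mathsf m\,n_x-n^2)\Big].
\end{multline*}
This holds for smooth data, and hence for $H^1$ data by approximation. Since $|\psi_{xx}|\lesssim\psi_x/|x|$, the last integral is $O(\mathcal D_\gamma)$. The term with $V'$ is at least $-C\gamma^{-2\ell-1}$.

Add to $\int\psi^+\mathsf mp$ the same functional for $u(t,-x)$ and a large multiple of $\mathcal I_\gamma$. We obtain a functional $\mathcal J_\gamma(t)$ which is bounded, depends on $\gamma$ only through $\gamma(t)$, and satisfies
\begin{equation}\label{eq:J}
\frac d{dt}\mathcal J_\gamma\ge\mathcal D_\gamma+\frac12\int|\psi|n^3-C\gamma^{-2\ell-1}.
\end{equation}
For $\gamma_0(t)=\sqrt{\epsilon_0t}$, the last term is integrable near $t=\infty$. So $\mathcal J_{\gamma_0}(t)$ converges as $t\to\infty$.

Fix $L\ge1$. For $T$ large, consider on $[T/2,2T]$ the curve
\[
\gamma(t)=\min\Big\{\gamma_0(t),\ \big(L^2+2\epsilon_0|t-T|\big)^{1/2}\Big\}.
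\]
It satisfies $|\dot\gamma|\le\epsilon_0/\gamma$ and agrees with $\gamma_0$ at both endpoints. Hence $\mathcal J_\gamma(2T)-\mathcal J_\gamma(T/2)\to0$ as $T\to\infty$, and \eqref{eq:J} gives
\[
\limsup_{T\to\infty}\int_{|t-T|\le L^2}\Big(\mathcal D_\gamma+\int_{|x|\ge L}n^3\Big)dt\le CL^{1-2\ell}.
\]
The argument after \eqref{eq:box} then yields
\begin{equation}\label{eq:tight}
\limsup_{T\to\infty}\int_{L\le|x|\le2L}|u(T)|^2\le CL^{2-2\ell}.
\end{equation}
Since $u$ is bounded in $H^1$ and $u_t$ in $H^{-1}$, $u$ is uniformly continuous on $\R^2$. So the bound on $n^3$ implies
\begin{equation}\label{eq:suptail}
\lim_{L\to\infty}\ \limsup_{T\to\infty}\|u(T)\|_{L^\infty(|x|\ge L)}=0 .
\end{equation}
A subsequence of $u(T_n+\cdot)$ converges locally uniformly to a solution $U\in L^\infty(\R,H^1)$ of \eqref{nls}. By \eqref{eq:tight}, $U$ is trapped. By \eqref{eq:suptail}, $u(T_n)\to U(0)$ in $L^\infty(\R)$.
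\end{proof}

\section{Proof of Proposition \ref{prop:mass}: the second virial inequality}\label{sec:vir2}

In this section we use the smooth odd weight
\[
\psi(x)=\phi(x)^{-2}\int_0^x\phi^2,\qquad\text{so that}\quad\psi'=1-2h\psi\quad\text{with}\quad h=\phi'/\phi .
\]
We claim that $\psi'\ge1/3$. This is clear at the points $x>0$ where $\phi'(x)\le0$. On $[x_0,\infty)$, $\phi$ is convex and tends to zero, so it decreases. Thus, if $\phi'(x)>0$, then $x<x_0$ and $\phi$ is concave on $[0,x]$. Hence $\phi'(x)\int_0^x\phi^2\le\int_0^x\phi^2\phi'=\phi(x)^3/3$, and the claim follows. For $x\ge R_0$, $\phi$ is a multiple of $x^{-\ell}$, and $\psi=c_1x^{2\ell}-x/(2\ell-1)$ with $c_1>0$. In particular $1/\psi'\in L^1$.

For compactly supported $f\in H^1$ set
\[
\mathcal Q(f)=\int\Big(2\psi'|f'|^2-\frac12\psi'''|f|^2-\psi V_0'|f|^2\Big).
\]

\begin{lemma}\label{lem:Q}
We have
\[
\mathcal Q(f)-\int\psi(W'+B_q')|f|^2\ge-C\delta\|f\|_{L^2(|x|\le R_0)}^2 .
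\]
\end{lemma}

\begin{proof}
Differentiating $\psi'=1-2h\psi$ twice and using $h'+h^2=V_0$, we find
\[
\frac12\psi'''+2h\psi''+2V_0\psi'+V_0'\psi=0 .
\]
So, if $f_0(0)=0$, an integration by parts on each half line gives
\begin{equation}\label{eq:Doob}
\mathcal Q(f_0)=2\int\psi'|f_0'-hf_0|^2\ge\frac23\int|f_0'-hf_0|^2=\frac23\int\big(|f_0'|^2+V_0|f_0|^2\big).
\end{equation}
In particular $\mathcal Q(f_0)\ge0$.

Write $f=f_0+f(0)\chi$, with $\chi$ as in Sect.\ \ref{sec:vir1}, and set $N=\|f\|_{L^2(|x|\le R_0)}$. Moving the derivative onto $\chi$ in the cross term, we get
\[
\mathcal Q(f)\ge\mathcal Q(f_0)-C|f(0)|N-C|f(0)|^2 .
\]
By \eqref{eq:Doob}, $\|f'\|_{L^2(-1,1)}^2\lesssim\mathcal Q(f_0)+N^2+|f(0)|^2$. Also $-\psi B_q'\ge-xB_q'/3$. So, by \eqref{eq:barrier}, the expression in the statement is at least
\[
\Big(1-\frac Cq\Big)\mathcal Q(f_0)+\Big(\frac q6-C\Big)|f(0)|^2-C|f(0)|N-C\delta N^2 .
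\]
For $q$ large this is at least $-C\delta N^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mass}]
Let $u$ be a trapped solution with mass $M$. For $R\ge R_0$ let $\chi_R=\chi(\cdot/R)$. Apply \eqref{eq:virial} with the weight $\psi\chi_R^2$, and Lemma \ref{lem:Q} with $f=\chi_Ru$. We obtain
\[
\frac d{dt}\int\psi\chi_R^2p\ge\frac12\int\psi'\chi_R^2n^2-C\delta M-CR^{2\ell-1}\int_{R\le|x|\le2R}\big(|u_x|^2+R^{-2}n+n^2\big).
\]
By \eqref{eq:shell}, the mean of the last term over long time intervals is $O(M/R)$. Moreover
\[
\Big(\int\chi_Rn\Big)^2\le\int\frac1{\psi'}\int\psi'\chi_R^2n^2,
\]
and $\int\chi_Rn\to M$ as $R\to\infty$, uniformly in $t$. The function $\int\psi\chi_R^2p$ is bounded in time. Averaging over $[0,T]$, letting $T\to\infty$ and then $R\to\infty$, we conclude that $M^2\lesssim\delta M$.
\end{proof}

\section{Proof of Proposition \ref{prop:cont}}\label{sec:cont}

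Let $H^D$ be $-\partial_x^2+V_0$ on $\R\setminus\{0\}$ with the Dirichlet condition at $0$. It is nonnegative because $\phi>0$ on $(0,\infty)$. It has no positive eigenvalues because $V_0\in L^1$. So its point spectrum is $\{0\}$, with eigenspace spanned by $\phi$ and $|\phi|$.

Apply Proposition \ref{prop:loc} to $e^{-\im\omega_jt}\phi_j$. We get $\|\phi_j\|_{\X^+}\lesssim1$ and $|\phi_j(0)|^2\lesssim1/q$. Along any sequence of potentials with $\delta\to0$, a subsequence of $\phi_j$ therefore converges in $L^2\cap L^4$. The limit is a normalized eigenfunction of $H^D$ with the same parity and with a nonpositive eigenvalue. This proves the first two claims.

The function $Pw$ is a trapped solution with source $PF$, and $\|PF\|_\Y\lesssim\|F\|_\Y$. So, by \eqref{eq:X}, it suffices to prove that $\|w\|_\loc\lesssim\|F\|_\Y$ when $w=Pw$ and $\delta_0$ is small.

If this is false, there are potentials with $\delta\to0$ and trapped solutions $w_n=Pw_n$ with $\|w_n\|_\loc=1$ and $\|F_n\|_\Y\to0$. After a time translation, $\|w_n(0)\|_{L^2}\ge1/2$. By \eqref{eq:X}, $w_n$ is bounded in $\X$ and $\|w_n(\cdot,0)\|_\ul\to0$. Since $\frac d{dt}\|w_n\|_{L^2}^2=2\Im(F_n,w_n)$, we have $\|w_n(t)\|_{L^2}\ge1/4$ for $|t|\le1$ and $n$ large.

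By the equation away from $x=0$ and the Aubin--Lions lemma, a subsequence converges in $L^2_\loc(\R,L^2(\R))$. The limit is a nonzero solution $w\in\X$ of $\im w_t=H^Dw$, orthogonal to $\phi$ and $|\phi|$. So $w(0)$ lies in the continuous subspace of $H^D$. By the RAGE theorem \cite[Sect.\ 5.2]{Teschl}, the mass of $w$ in any bounded interval tends to zero in time average. This contradicts $0\ne w\in\X$.\qed

\section{The discrete modes}\label{sec:modes}

Let $u\ne0$ be a trapped solution of \eqref{nls}, with mass $M$. By Propositions \ref{prop:loc} and \ref{prop:mass}, $\|u\|_{\X^+}^2\lesssim M\lesssim\delta$. Let $u_1$ and $u_2$ be the even and odd parts of $u$. For $\{j,k\}=\{1,2\}$,
\begin{equation}\label{eq:uj}
\im\partial_tu_j=Hu_j+F_j,\qquad F_j=|u_j|^2u_j+G_j,\qquad G_j=2|u_k|^2u_j+u_k^2\overline{u_j}.
\end{equation}
We write
\[
u_j=A_j(t)\phi_j+\eta_j,\qquad\eta_j=Pu_j,\qquad\alpha_j=\sup_t|A_j(t)|\le\sqrt M .
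\]
By \eqref{eq:tri} and \eqref{eq:P}, $\|\eta_j\|_\X\lesssim M\|u_j\|_\X$. Since $M$ is small,
\begin{equation}\label{eq:sizes}
\|u_j\|_\X\lesssim\alpha_j,\quad\|\eta_j\|_\X\lesssim M\alpha_j,\quad\|F_j\|_{\Y^+}\lesssim M\alpha_j,\quad\|G_j\|_{\Y^+}\lesssim\alpha_j\alpha_k^2 .
\end{equation}
We also have
\begin{equation}\label{eq:A}
|A_1|^2+|A_2|^2=M(1+O(M^2)),\qquad\im\dot A_j=\omega_jA_j+(F_j,\phi_j).
\end{equation}

\subsection{One dominant mode}

The first lemma says that a dominant component is stationary, up to errors quadratic in the other one. Its proof uses no family of standing waves, so it remains valid when the frequency reaches the continuous spectrum.

\begin{lemma}\label{lem:osc}
Suppose that $|A_j(t)|^2\ge M/2$ for all $t$. Write $A_j=ae^{\im\theta}$ with $a>0$, and set
\[
\xi=e^{-\im\theta}\eta_j,\qquad a_0=\int_0^1a\,dt,\qquad\xi_0=\int_0^1\xi\,dt .
\]
Then
\begin{equation}\label{eq:osc}
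\sup_t|a-a_0|\lesssim\alpha_k^2/\alpha_j,\qquad\|\xi-\xi_0\|_\X\lesssim\alpha_j\alpha_k^2 .
\end{equation}
If $\alpha_k=0$, then $u$ is a standing wave, determined up to a phase by $j$ and $M$.
\end{lemma}

\begin{proof}
Note that $a$, $\alpha_j$ and $\sqrt M$ are comparable. We denote by a superscript $s$ the time translation by $s$, and we set
\[
\Delta_a=\sup_{s,t}|a^s-a|,\qquad\Delta_\xi=\sup_s\|\xi^s-\xi\|_\X .
\]
Fix $s$. Let $v=u_j$, $\vartheta=\theta^s-\theta$ and
\[
w=v^s-e^{\im\vartheta}v=e^{\im\theta^s}\big((a^s-a)\phi_j+\xi^s-\xi\big).
\]
Then $w$ is trapped, $\|w\|_\X\lesssim\Delta_a+\Delta_\xi$, and $\im w_t=Hw+F$ with
\[
F=\big(|v^s|^2v^s-e^{\im\vartheta}|v|^2v\big)+\big(G_j^s-e^{\im\vartheta}G_j\big)+\dot\vartheta e^{\im\vartheta}v .
\]
By \eqref{eq:A},
\begin{equation}\label{eq:theta}
\dot\theta=-\omega_j-a^{-1}\Re\big(|a\phi_j+\xi|^2(a\phi_j+\xi)+e^{-\im\theta}G_j,\phi_j\big).
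\end{equation}
So \eqref{eq:tri} and \eqref{eq:sizes} give $\|\dot\vartheta\|_\ul\lesssim\sqrt M(\Delta_a+\Delta_\xi)+\alpha_k^2$. Using $\|v\|_{\X^+}\lesssim\sqrt M$ for the last term of $F$, we obtain from \eqref{eq:P}
\[
\Delta_\xi\lesssim M(\Delta_a+\Delta_\xi)+\sqrt M\,\alpha_k^2 .
\]
On the other hand, $a^2+\|\xi\|_{L^2}^2+\|u_k\|_{L^2}^2=M$ for all $t$. By \eqref{eq:sizes},
\[
\sqrt M\,\Delta_a\lesssim\alpha_k^2+M^{3/2}\Delta_\xi .
\]
For $M$ small, these two inequalities give $\Delta_a\lesssim\alpha_k^2/\sqrt M$ and $\Delta_\xi\lesssim\sqrt M\alpha_k^2$. Averaging over the translations gives \eqref{eq:osc}.

If $\alpha_k=0$, then $u=u_j$ and $a$, $\xi$ are constant in time. By \eqref{eq:theta} so is $\dot\theta$, and $u$ is a standing wave. Given a second standing wave with the same parity and mass, repeat the computation with it in place of $v^s$. It shows that the two waves have the same $a$ and the same $\xi$.
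\end{proof}

\subsection{Absence of radiation}

The natural frequency scale is
\[
\varepsilon=|\omega_1|+M,
\]
which tends to $0$ as $\delta\to0$. For $\varphi\in C_c^\infty(0,\infty)$ and a function $f(t)$, set
\[
\widehat\varphi(\tau)=\int\varphi(\sigma)e^{\im\sigma\tau}d\sigma,\qquad
\Lambda_\varphi f=\varepsilon\int_\R\widehat\varphi(\varepsilon t)f(t)\,dt .
\]
Thus $\Lambda_\varphi$ detects the oscillations $e^{-\im\varepsilon\sigma t}$ with $\sigma>0$, which resonate with the continuous spectrum.

\begin{lemma}\label{lem:rad}
Suppose that $F_j=A_j(t)F^0(x)+F^1(t,x)$ with $\|F^0\|_{\Y^+}\lesssim\varepsilon$. For each $\varphi\in C_c^\infty(0,\infty)$, and for $\delta$ small enough depending on $\varphi$,
\begin{equation}\label{eq:rad}
\varepsilon|\Lambda_\varphi A_j|+|\Lambda_\varphi(F^1,\phi_j)|\le C_\varphi\sqrt\varepsilon\,\|F^1\|_{\Y^+}.
\end{equation}
\end{lemma}

\begin{proof}
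Let $e(x,k)$ solve $-e''+Ve=k^2e$ with the same Cauchy data at $x=0$ as $\phi_j$. It is entire in $k$, has the parity of $\phi_j$, and equals $\phi_j$ for $k=\im|\omega_j|^{1/2}$. We first prove that
\begin{equation}\label{eq:e}
|e(x,k)|\lesssim\jx^{\ell+1}e^{|\Im k||x|}.
\end{equation}
For $x\ge0$ we have the Volterra equation
\[
e(x)=\phi_j(0)\cos kx+\phi_j'(0)\frac{\sin kx}k+\int_0^x\frac{\sin k(x-x')}kV(x')e(x')\,dx' .
\]
It shows that $|e|\le e^{|\Im k|x}Y(x)$, where $Y''=|V|Y$, $Y(0)=|\phi_j(0)|$ and $Y'(0)=|\phi_j'(0)|$.

The interval $[0,q^{-2}]$ has length $q^{-2}$, and on it $\int|V|=O(q)$. Integrating the equations across it, we see that $Y$ and $Y'$ are $O(q|\phi_j(0)|+|\phi_j'(0)|)$ there. We also see that
\[
\phi_1'(q^{-2})=\tfrac q2\phi_1(0)(1+O(q^{-1})),\qquad\phi_2'(q^{-2})=\phi_2'(0)(1+O(q^{-1})).
\]
These two numbers are bounded, because $\phi_j$ and $\phi_j''$ are bounded in $L^2(q^{-2},1)$. So $Y$ and $Y'$ are bounded on $[0,R_0]$. Beyond $R_0$, $Y$ is a combination of $x^{\ell+1}$ and $x^{-\ell}$. This proves \eqref{eq:e}.

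Fix a compact interval $I\subset(0,\infty)$ containing the support of $\varphi$. For the rest of the proof, constants may depend on $I$. We claim that
\begin{equation}\label{eq:r}
\begin{gathered}
e(x,\sqrt{\varepsilon\sigma})=\phi_j(x)+\sqrt\varepsilon\,\mathsf r(x,\sigma),\\
|\partial_\sigma^i\mathsf r|\lesssim\jx^{\ell+3}\quad\text{for }\sigma\in I,\ i=0,1,2 .
\end{gathered}
\end{equation}
By \eqref{eq:e} and Cauchy's estimate on discs of radius $\jx^{-1}$, we have $|\partial_k^ie|\lesssim\jx^{\ell+1+i}$ whenever $|\Im k||x|\le1$. This gives \eqref{eq:r} for $i=1,2$. Since $|\omega_j|\le\varepsilon$, it also gives the case $i=0$ for $|x|\le\varepsilon^{-1/2}$. For larger $|x|$, use $|e|+|\phi_j|\lesssim\jx^{\ell+1}\le\sqrt\varepsilon\jx^{\ell+2}$.

Now let
\[
\Phi(t,x)=\int\varphi(\sigma)e^{\im\varepsilon\sigma t}e(x,\sqrt{\varepsilon\sigma})\,d\sigma .
\]
Since $V\in L^1$, in each parity class the spectral measure of $H$ has a positive continuous density on $(0,\infty)$, see \cite[Chapter 9]{Teschl}. So $\Phi(0)$ lies in the absolutely continuous subspace of $H$, and $\Phi(t)=e^{\im tH}\Phi(0)$ tends weakly to $0$ in $L^2$ as $t\to\pm\infty$. As $u_j$ is trapped, $\int u_j\Phi\,dx\to0$. Since $\frac d{dt}\int u_j\Phi=-\im\int F_j\Phi$, we obtain
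\begin{equation}\label{eq:norad}
\iint F_j\Phi\,dx\,dt=0 .
\end{equation}
Two integrations by parts in $\sigma$ and \eqref{eq:r} give
\[
|\Phi(t,x)-\widehat\varphi(\varepsilon t)\phi_j(x)|\lesssim\sqrt\varepsilon\,\|\varphi\|_{C^2}(1+\varepsilon|t|)^{-2}\jx^{\ell+3}.
\]
In particular \eqref{eq:norad} converges absolutely.

Set $d(\sigma)=\int F^0\mathsf r(\cdot,\sigma)\,dx$, so that $\|d\|_{C^2(I)}\lesssim\varepsilon$. Multiplying \eqref{eq:norad} by $\varepsilon$, we get
\[
\Lambda_\varphi(F_j,\phi_j)+\sqrt\varepsilon\,\Lambda_{d\varphi}A_j=O\big(\sqrt\varepsilon\,\|\varphi\|_{C^2}\|F^1\|_{\Y^+}\big).
\]
On the other hand, by \eqref{eq:A},
\begin{equation}\label{eq:LA}
\Lambda_\varphi(F_j,\phi_j)=\varepsilon\Lambda_{(\sigma+|\omega_j|/\varepsilon)\varphi}A_j .
\end{equation}
Hence $\varepsilon|\Lambda_{\mathsf s\varphi}A_j|\lesssim\sqrt\varepsilon\|\varphi\|_{C^2}\|F^1\|_{\Y^+}$, where $\mathsf s=\sigma+|\omega_j|/\varepsilon+\varepsilon^{-1/2}d$. For $\delta$ small, $1/\mathsf s$ is bounded in $C^2(I)$. Replacing $\varphi$ by $\varphi/\mathsf s$ gives the bound on $\Lambda_\varphi A_j$ in \eqref{eq:rad}. The other bound follows from this one, from \eqref{eq:LA} and from $|(F^0,\phi_j)|\lesssim\varepsilon$.
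\end{proof}

\section{Proof of Proposition \ref{prop:rigid}: Fermi Golden Rule}\label{sec:FGR}

By \eqref{eq:A} and Lemma \ref{lem:osc}, it is enough to show that $\alpha_1\alpha_2=0$ for every trapped solution when $\delta_0$ is small. Suppose instead that there is a sequence of potentials with $\delta\to0$, and of trapped solutions with $\alpha_1\alpha_2>0$. We omit the index and pass to subsequences freely. The symbol $o(\cdot)$ refers to this sequence, and for functions of $t$ it is meant in the norm $\|\cdot\|_\ul$.

We use the Hardy space $H^\infty$ of the upper half plane through the following facts, see \cite[Chapter II]{Garnett}. A bounded function $f(\tau)$ belongs to $H^\infty$ if and only if $\int f\widehat\varphi\,d\tau=0$ for all $\varphi\in C_c^\infty(0,\infty)$. Thus $H^\infty$ is closed under uniform limits, and under differentiation when the derivative is bounded. A trigonometric polynomial lies in $H^\infty$ exactly when it contains no term $e^{\im\lambda\tau}$ with $\lambda<0$. A nonzero element of $H^\infty$ cannot vanish on a set of positive measure.

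\subsection{The limit system}

The closed sets $\{t\ |\ |A_j(t)|\ge\alpha_j/2\}$, $j=1,2$, are nonempty. They cover $\R$ by \eqref{eq:A}, so they intersect. We translate time so that $t=0$ belongs to both. Let $g=\int\phi^4$. We may assume that the following limits exist:
\[
\lambda_j=\lim\frac{|\omega_j|}\varepsilon,\qquad\mu=\lim\frac{gM}\varepsilon,\qquad\beta_j=\lim\frac{g\alpha_j^2}\varepsilon .
\]
They satisfy
\begin{equation}\label{eq:param}
\lambda_1+\mu/g=1,\qquad0\le\lambda_2\le\rho\lambda_1,\qquad0\le\beta_j\le\mu .
\end{equation}
By Proposition \ref{prop:cont}, the integrals of $\phi_1^4$, $\phi_1^2\phi_2^2$ and $\phi_2^4$ all tend to $g$. So \eqref{eq:sizes} and \eqref{eq:A} give
\begin{equation}\label{eq:proj}
(F_j,\phi_j)=gMA_j+2g\Re(A_1\overline{A_2})A_k+o(M\alpha_j).
\end{equation}
By \eqref{eq:A} and the Arzel\`a--Ascoli theorem, $A_j(\tau/\varepsilon)/\alpha_j\to z_j(\tau)$ locally uniformly. Here $|z_j|\le1$, $z_1(0)z_2(0)\ne0$, and
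\begin{equation}\label{eq:dimer}
\begin{aligned}
\im\dot z_1&=(\mu-\lambda_1)z_1+\beta_2rz_2, &\qquad r&=2\Re(z_1\overline{z_2}),\\
\im\dot z_2&=(\mu-\lambda_2)z_2+\beta_1rz_1, &\qquad \mu&=\beta_1|z_1|^2+\beta_2|z_2|^2 .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:Hardy}
The functions $z_1$, $z_2$ and $rz_2$ belong to $H^\infty$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:rad} with $F^0=0$ and \eqref{eq:sizes} give $|\Lambda_\varphi A_j|\le C_\varphi\sqrt\varepsilon\,\alpha_j$. Hence $z_j\in H^\infty$.

For the last claim we find a decomposition $F_1=A_1F^0+F^1$ as in Lemma \ref{lem:rad}, and a bounded sequence of constants $c$, such that
\begin{equation}\label{eq:F1}
\begin{gathered}
\|F^1\|_{\Y^+}=O(\alpha_1\alpha_2^2),\\
(F^1,\phi_1)=gc\,\alpha_2^2A_1+2g\Re(A_1\overline{A_2})A_2+o(\alpha_1\alpha_2^2).
\end{gathered}
\end{equation}
Dividing \eqref{eq:rad} by $\alpha_1\alpha_2^2$ then shows that $(\lim c)z_1+rz_2\in H^\infty$, which proves the lemma.

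If $M/\alpha_2^2$ is bounded, take $F^0=0$. Then \eqref{eq:F1} follows from \eqref{eq:sizes} and \eqref{eq:proj}.

Otherwise we may assume that $\alpha_2^2/M\to0$. Then Lemma \ref{lem:osc} applies with $j=1$, and $\alpha_1^2$ is comparable to $M$. Set $y=\phi_1+\xi/a$ and $y_0=\phi_1+\xi_0/a_0$. By \eqref{eq:sizes} and \eqref{eq:osc},
\[
\|y-\phi_1\|_\X\lesssim M,\qquad\|y-y_0\|_\X+\sup_t|a^2-a_0^2|\lesssim\alpha_2^2 .
\]
Since $|u_1|^2u_1=A_1a^2|y|^2y$, we take
\[
F^0=a_0^2|y_0|^2y_0,\qquad F^1=A_1\big(a^2|y|^2y-a_0^2|y_0|^2y_0\big)+G_1 .
\]
By \eqref{eq:tri}, $\|F^0\|_{\Y^+}\lesssim M\le\varepsilon$ and $\|F^1\|_{\Y^+}\lesssim\alpha_1\alpha_2^2$. Moreover
\[
(F^1,\phi_1)=g(a^2-a_0^2)A_1+g\big(2|A_2|^2A_1+A_2^2\overline{A_1}\big)+o(\alpha_1\alpha_2^2).
\]
Conservation of mass, \eqref{eq:sizes} and \eqref{eq:osc} give
\[
a^2+|A_2|^2=M-\|\xi\|_{L^2}^2-\|\eta_2\|_{L^2}^2=M-\|\xi_0\|_{L^2}^2+o(\alpha_2^2).
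\]
So $a^2-a_0^2=c\alpha_2^2-|A_2|^2+o(\alpha_2^2)$ with $c$ constant in time. The sequence $c$ is bounded because $|a^2-a_0^2|\lesssim\alpha_2^2$. This yields \eqref{eq:F1}.
\end{proof}

\subsection{Rigidity of the limit system}

The next lemma contradicts Lemma \ref{lem:Hardy}, and so completes the proof of Proposition \ref{prop:rigid}.

\begin{lemma}
Assume \eqref{eq:param}. There is no bounded solution of \eqref{eq:dimer} with $z_1(0)z_2(0)\ne0$ and $z_1,z_2,rz_2\in H^\infty$.
\end{lemma}

\begin{proof}
Suppose there is one. For $T>0$, the function $f=z_2/(\tau+\im T)$ and its derivative are in $L^2$, and $f$ has only nonnegative frequencies. So $\Re\int\im\dot f\,\overline f\le0$. By \eqref{eq:dimer},
\[
\Re(\im\dot z_2\overline{z_2})=(\mu-\lambda_2)|z_2|^2+\tfrac12\beta_1r^2 .
\]
Hence $(\mu-\lambda_2-T^{-1})\|f\|_{L^2}^2\le0$. Letting $T\to\infty$ gives $\mu\le\lambda_2$. Then \eqref{eq:param} forces $\lambda_1>0$, and
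\begin{equation}\label{eq:nu}
\nu:=\lambda_1-\lambda_2>\tfrac23\lambda_1>2\lambda_2\ge2\mu .
\end{equation}

Set $X=z_1\overline{z_2}$ and $Z=\beta_1|z_1|^2-\beta_2|z_2|^2$, so that $|Z|\le\mu$. From \eqref{eq:dimer} we get $\dot X=\im\nu X+\im rZ$. Taking real and imaginary parts,
\begin{equation}\label{eq:rr}
2X=r-\frac\im\nu\dot r,\qquad\ddot r=-\nu(\nu+2Z)r .
\end{equation}
Since $X(0)\ne0$ and $\nu+2Z>0$, the function $r$ is not constant. The first identity in \eqref{eq:rr} gives
\begin{equation}\label{eq:rz}
\im\dot r\,z_2=\nu\big(rz_2-2|z_2|^2z_1\big),\qquad\im\dot r\,z_1=\nu\big(2|z_1|^2z_2-rz_1\big).
\end{equation}
We distinguish three cases.

\smallskip
\noindent\textit{Case $\beta_1=0$.} Then $z_2=z_2(0)e^{\im(\lambda_2-\mu)\tau}$ and $Z=-\mu$. So $r$ is a nonzero real sinusoid of frequency $\nu_-=\sqrt{\nu(\nu-2\mu)}$. By \eqref{eq:nu}, $\nu_-\ge\nu-2\mu>\lambda_2-\mu$. Thus $rz_2$ contains the negative frequency $\lambda_2-\mu-\nu_-$, which is impossible.

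\smallskip
\noindent\textit{Case $\beta_2=0<\beta_1$.} Then $z_1=z_1(0)e^{\im(\lambda_1-\mu)\tau}$ and $Z=\mu$. So $r=\overline c\,e^{\im\nu_+\tau}+c\,e^{-\im\nu_+\tau}$ with $c\ne0$ and $\nu_+=\sqrt{\nu(\nu+2\mu)}$. By \eqref{eq:rz},
\[
2|z_1(0)|^2\,rz_2=r\Big(r+\frac\im\nu\dot r\Big)z_1 .
\]
The lowest frequency on the right is $\lambda_1-\mu-2\nu_+$, with coefficient $c^2(1+\nu_+/\nu)z_1(0)\ne0$. This frequency is negative, because $2\nu_+\ge2\nu>\lambda_1$. Again this is impossible.

\smallskip
\noindent\textit{Case $\beta_1\beta_2>0$.} By \eqref{eq:dimer} and \eqref{eq:rr}, there are constants $c_1,c_2$ such that
\[
|z_1|^2=c_1+\frac{\beta_2}{2\nu}r^2,\qquad|z_2|^2=c_2-\frac{\beta_1}{2\nu}r^2 .
\]
Combining this with \eqref{eq:dimer} and \eqref{eq:rz}, we find for every integer $m\ge0$
\begin{align*}
\im\partial_\tau(r^mz_1)&=(m+1)\beta_2r^{m+1}z_2+(\mu-\lambda_1-m\nu)r^mz_1+2m\nu c_1r^{m-1}z_2,\\
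\im\partial_\tau(r^mz_2)&=(m+1)\beta_1r^{m+1}z_1+(\mu-\lambda_2+m\nu)r^mz_2-2m\nu c_2r^{m-1}z_1 .
\end{align*}
By induction, $r^mz_1$ and $r^mz_2$ belong to $H^\infty$ for all $m$. By the Weierstrass theorem, $\Gamma(r)z_1\in H^\infty$ for every continuous function $\Gamma$. Since $r$ is continuous and not constant, we can choose $\Gamma$ so that $\Gamma(r(0))\ne0$ and $\Gamma(r)$ vanishes on an interval. Then $\Gamma(r)z_1$ is a nonzero element of $H^\infty$ which vanishes on an interval. This is the final contradiction.
\end{proof}

\end{document}
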